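\documentclass[11pt]{article}
\usepackage[a4paper,width=147mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools,parskip}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{mainthm}{Theorem \ref*{thm:main}}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}

\newcommand{\ZZ}{\mathbb Z}
\newcommand{\RR}{\mathbb R}
\newcommand{\FF}{\mathbb F}
\newcommand{\HH}{\mathbb H}
\newcommand{\RP}{\mathbb{RP}}
\newcommand{\pp}{\mathfrak p}
\newcommand{\qq}{\mathfrak q}
\newcommand{\Fac}{\mathcal F}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Non-cobordant hyperbolic manifolds\\ from congruences modulo $11$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of Chen's theorem that, for $n\ge4$ not of the form $4m+3$, some closed hyperbolic $n$-manifold does not bound. The proof covers the dimensions $4m+3\ge7$ as well. We write down an arithmetic manifold with an action of $\ZZ_2^n$, and check that it has the same fixed point data as a projective bundle that does not bound.
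\end{abstract}

\section{Introduction}

Two smooth closed $n$-manifolds are \emph{cobordant} if together they form the boundary of a compact manifold; no orientations are involved. The equivalence classes make up the cobordism group $\mathcal N_n$, which by Thom's computation~\cite{thom} vanishes only for $n=1,3$. Following~\cite{chen}, we call a manifold \emph{non-cobordant} if its class is nonzero.

Every closed flat manifold bounds~\cite{hr}. Chen~\cite[Theorem~1.1]{chen} showed that hyperbolic manifolds behave differently: connected, closed, non-cobordant ones exist for all $n\ge4$ with $n\not\equiv3\pmod4$. He asked about the remaining dimensions~\cite[Question~1.2]{chen}. We give a direct proof of his theorem, which also answers this question.

\begin{thm}\label{thm:main}
Every dimension $n\ge4$ contains a connected closed hyperbolic manifold that is non-cobordant.
\end{thm}

For even $n$ our manifold is cobordant to $\RP^n$, so its Euler characteristic is odd. The earlier examples with this property that we know of have dimension $2$ or $4$, the latter due to Ratcliffe and Tschantz (see~\cite[Section~5.3]{chen}).

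Chen starts from involutions of a $3$-manifold, whose fixed sets are found by computer. He raises the dimension one step at a time with the embedding theorem of Kolpakov, Reid and Slavich~\cite{krs}, which rests on the separability results of~\cite{bhw}. At each step, a formula in the normal classes of the fixed set decides whether to cut and reglue along a hypersurface.

The proof below needs no embedding or separability theorem, no induction on the dimension and no computer. We define a manifold $M=\HH^n/\Gamma$ directly, with $\Gamma$ the kernel of an explicit map from a congruence group onto $\ZZ_2^n$. A point of $M$ fixed by the whole of $\ZZ_2^n$ comes from an orthogonal basis of a lattice, and such bases are easy to classify. The fixed points turn out to match those of a projective bundle $N$. A classical theorem of Conner and Floyd then shows that $M$ is cobordant to $N$, and it remains to compute one Stiefel--Whitney number of $N$.

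Several ideas are borrowed. Detecting the cobordism class of a hyperbolic manifold by fixed points, and twisting along hypersurfaces, come from~\cite{chen}. Charney and Davis~\cite{cd} used congruence subgroups normalized by coordinate reflections to build a hyperbolic analog of the cube. Bustamante, Reyes and Riolo~\cite{brr} use such pieces to obtain hyperbolic manifolds with many nonzero characteristic classes, but their manifolds all bound. Our construction is similar in spirit, with the cube replaced by the product of a cube and a simplex. Our lattice is the one studied by Bugaenko~\cite{bug}, and homomorphisms that count crossings with hypersurfaces go back to Millson~\cite{millson}. Colorings are due to Vesnin~\cite{vesnin} and to Davis and Januszkiewicz~\cite{dj}, and projective bundles are standard representatives of cobordism classes~\cite{stong}.

\subsection*{Structure of the paper}
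Section~\ref{sec:fixed} describes the fixed point data that $M$ and $N$ will share. We construct $N$ in Section~\ref{sec:proj} and $M$ in Section~\ref{sec:arith}. In Section~\ref{sec:main} we find the fixed points of $M$ and prove Theorem~\ref{thm:main}.

\section{Cobordism and fixed points}\label{sec:fixed}

We use two facts about cobordism. The first is that Stiefel--Whitney numbers are cobordism invariants and vanish on boundaries~\cite[\S4]{ms}. In the second, as everywhere below, a \emph{fixed point} of an action is a point fixed by the entire group.

\begin{thm}[{Conner--Floyd~\cite[Theorem~30.1]{cf}}]\label{thm:cf}
A closed manifold on which $\ZZ_2^k$ acts smoothly without fixed points is a boundary.
\end{thm}

Fix $n\ge2$ and write $n=a+b$ with $a\ge1$, $b\ge0$. In the end $b$ will be $0$, $2$ or $4$. Consider the polytope
\[
P\coloneqq[0,1]^b\times\Delta^a .
\]
Its set of facets $\Fac$ consists of opposite pairs $F_j,F_j'$ ($1\le j\le b$) coming from the cube, and of $F_{b+1},\dots,F_{n+1}$ coming from the simplex. We call the subscript of a facet its \emph{index}. A set of $n$ facets meets at a vertex exactly when their indices are distinct and the one missing index is greater than $b$.

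Let $V\simeq\ZZ_2^n$ be the $\ZZ_2$-vector space with generators $v_1,\dots,v_{n+1}$ and the single relation $v_{b+1}+\dots+v_{n+1}=0$. Give each facet a \emph{color} in $V$:
\[
\lambda(F_i)\coloneqq v_i,\qquad \lambda(F_j')\coloneqq v_j+v_{j+1}.
\]
The $n$ colors at a vertex $\sigma$ form a basis of $V$. Indeed, their span contains $v_{b+1},\dots,v_{n+1}$, and hence $v_b,\dots,v_1$ in turn. Let $T_\sigma$ be the representation of $V$ on $\RR^n$ in which these colors act as the $n$ coordinate reflections.

\begin{defin}
A closed $n$-manifold with a smooth $V$-action is \emph{modeled on $P$} if its fixed points are in bijection with the vertices of $P$, and the tangent representation at the point corresponding to $\sigma$ is isomorphic to $T_\sigma$.
\end{defin}

\begin{lemma}\label{lem:compare}
Any two manifolds $M,N$ modeled on $P$ are cobordant.
\end{lemma}
\begin{proof}
Remove a small invariant ball around each fixed point of $M\sqcup N$, and glue corresponding boundary spheres equivariantly. The result is obtained from $M\sqcup N$ by $0$-surgeries, so it is cobordant to $M\sqcup N$. It has no fixed points, so it bounds by Theorem~\ref{thm:cf}.
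\end{proof}

\section{A projective bundle}\label{sec:proj}

In this section we describe the small cover~\cite{dj} of $(P,\lambda)$, which is an $\RP^a$-bundle over a flat $b$-manifold. We derive the few properties that we need.

In the Euclidean space with coordinates $(z_F)_{F\in\Fac}$, let $Z\simeq(S^1)^b\times S^a$ be given by
\[
z_{F_j}^2+z_{F_j'}^2=1\quad(1\le j\le b),\qquad z_{F_{b+1}}^2+\dots+z_{F_{n+1}}^2=1 .
\]
The group $\ZZ_2^{\Fac}$ acts on $Z$ by sign changes. Extend $\lambda$ to a linear surjection $\ZZ_2^{\Fac}\to V$, with kernel $K$. The stabilizer of $z\in Z$ is generated by the facets $F$ with $z_F=0$. These share a vertex, so their colors are independent. Hence $K$ acts freely, and $N\coloneqq Z/K$ is a closed $n$-manifold with a $V$-action.

The image of $z$ in $N$ is fixed exactly when the stabilizer of $z$ maps onto $V$, that is, when $z_F=0$ for all $n$ facets at some vertex $\sigma$. For a given $\sigma$, these points $z$ form one $\ZZ_2^{\Fac}$-orbit, so they give one fixed point of $N$. The $n$ vanishing coordinates form a chart there, in which $V$ acts by $T_\sigma$. Thus $N$ is modeled on $P$.

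\begin{prop}\label{prop:N}
Let $n\ge4$. Take $b=0$ if $n$ is even, $b=2$ if $n\equiv1\pmod4$, and $b=4$ if $n\equiv3\pmod4$. Then $N$ is non-cobordant.
\end{prop}
\begin{proof}
If $n$ is even, then $N=\RP^n$, which has $w_n\ne0$. Assume that $n$ is odd, so that $a\ge3$ and $a\equiv3\pmod4$. We use cohomology with $\ZZ_2$ coefficients.

Each coordinate $z_F$ is a section of a line bundle $\xi_F=(Z\times\RR)/K$ over $N$. Put $t_F\coloneqq w_1(\xi_F)$. The radial vector fields of the spheres give an invariant framing of the normal bundle of $Z$. Hence $TN$ is stably isomorphic to $\bigoplus_F\xi_F$, and $w(N)=\prod_F(1+t_F)$. In particular, the power sums $s_k\coloneqq\sum_Ft_F^k$ are polynomials in the Stiefel--Whitney classes of $N$.

The classes $t_F$ satisfy the linear equations that define $K$ in $\ZZ_2^{\Fac}$. With $y_j\coloneqq t_{F_j'}$, $y_0\coloneqq0$ and $c\coloneqq t_{F_{n+1}}$, these read
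\[
t_{F_j}=y_j+y_{j-1}\quad(1\le j\le b),\qquad t_{F_{b+1}}=c+y_b,\qquad t_{F_{b+2}}=\dots=t_{F_{n+1}}=c .
\]
The coordinates of any one sphere have no common zero, while the $n$ coordinates at a vertex vanish together, transversally, at one point of $N$. Therefore
\[
y_j^2=y_{j-1}y_j,\qquad c^a(c+y_b)=0,\qquad y_1\cdots y_b\,c^a\ne0 .
\]
The first relation reduces any monomial in $y_1,\dots,y_b$ to a square-free one or to zero, so monomials of degree greater than $b$ in these classes vanish. Since $a$ is odd and $a+2>b$, we get
\[
s_{a+2}=c^{a+2}+(c+y_b)(c^4+y_b^4)^{(a+1)/4}\equiv c^{a+2}=y_b^2\,c^a \pmod{y_b^4}.
\]
If $b=2$, then $y_2^4=0$, and so $s_n=y_2^2c^a=y_1y_2c^a\ne0$.

If $b=4$, then $s_2=y_2^2+y_3^2+y_4^2$, because $y_1^2=0$ and $a$ is odd. Using $s_2y_4^4=0$ and $y_4^4=y_3^2y_4^2$, we find
\[
s_2s_{n-2}=(y_2^2+y_3^2+y_4^2)\,y_4^2\,c^a=y_2^2y_4^2\,c^a=y_1y_2y_3y_4\,c^a\ne0 .
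\]
In both cases $N$ has a nonzero Stiefel--Whitney number.
\end{proof}

\section{An arithmetic manifold}\label{sec:arith}

In this section we construct a closed hyperbolic $n$-manifold with a $V$-action.

Let $\phi=(1+\sqrt5)/2$ and $R=\ZZ[\phi]$. This ring is a principal ideal domain in which $2$ is prime. Its units are $\pm\phi^k$, so a positive unit with positive Galois conjugate is the square of a unit. We have $11R=\pp\qq$, where $\pp$ and $\qq$ are the kernels of the maps $R\to\FF_{11}$ given by $\phi\mapsto8$ and $\phi\mapsto4$. The unit $\omega\coloneqq-\phi^5=-5\phi-3$ is negative, has positive conjugate, and satisfies
\[
\omega\equiv1\pmod\pp,\qquad\omega\equiv-1\pmod\qq .
\]
We will use that neither $2$ nor $-1$ is a square in $\FF_{11}$.

Equip $L\coloneqq R^{n+1}\subset\RR^{n+1}$, with standard basis $e_1,\dots,e_{n+1}$, with the unimodular form
\[
\ip xx\coloneqq x_1^2+\dots+x_n^2+\omega x_{n+1}^2 .
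\]
Let $\HH^n$ be the upper sheet of the hyperboloid $\ip xx=-1$, and let $G$ be the group of isometries of $L$ that preserve $\HH^n$. The conjugate form is positive definite, so $G$ is a discrete cocompact group of isometries of $\HH^n$. This is the standard construction of arithmetic lattices~\cite[Proposition~6.4.4]{morris}.

Put $I_i\coloneqq11R$ for $i\le b$ and $I_i\coloneqq\pp$ for $i>b$, so that $\ip{e_i}{e_i}\equiv1\pmod{I_i}$ for every $i$. Define a subgroup of finite index in $G$ by
\[
\Lambda\coloneqq\{g\in G: ge_i\equiv\pm e_i \pmod{I_i}\ \text{ for } i=1,\dots,n+1\}.
\]
Writing the signs as $(-1)^{\chi_i(g)}$ gives a homomorphism $\chi=(\chi_i)\colon\Lambda\to\ZZ_2^{n+1}$.

The kernel of $\chi$ is torsion-free, by Minkowski's argument. Indeed, let $\pi$ generate $\pp$, and suppose that $(1+\pi^kA)^\ell=1$ with $\ell$ prime, $k\ge1$ and $A\not\equiv0\pmod\pi$. Expanding gives first $\ell A\equiv0\pmod\pi$, so $\ell=11$, and then $11A\equiv0\pmod{\pi^2}$, which is false. Consequently, $\chi$ is injective on the finite stabilizer $\Lambda_x$ of any point $x\in\HH^n$.

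\begin{lemma}\label{lem:forbidden}
No element $g\in\Lambda$ of finite order has $\chi_i(g)=0$ for all $i\le b$ and $\chi_i(g)=1$ for all $i>b$.
\end{lemma}
\begin{proof}
Such a $g$ would be an involution. Its eigenlattices $L_+,L_-$ are orthogonal and satisfy $2L\subset L_+\oplus L_-\subset L$, so the Gram determinant $d$ of $L_+$ divides a power of $2$. Since $g$ fixes a point of $\HH^n$, we have $d<0$, while the conjugate of $d$ is positive. Hence $d=2^k\omega\eta^2$ for some $k\ge0$ and some unit $\eta$.

Modulo $\pp$ or $\qq$, the number $2$ is invertible, so a basis of $L_+$ reduces to a basis of the fixed space of $g$. Modulo $\pp$, this space is spanned by $e_1,\dots,e_b$, so $L_+$ has rank $b$. Modulo $\qq$, it has dimension $b$ and contains $e_1,\dots,e_b$, so it is again their span. Thus $d$ is a square modulo both primes. This makes both $2^k$ and $-2^k$ squares in $\FF_{11}$, a contradiction.
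\end{proof}

\subsection{Mirrors}

A \emph{mirror} is a hyperplane of $\HH^n$ whose reflection belongs to $\Lambda$. Since $\Lambda$ is discrete, the mirrors form a locally finite family.

\begin{lemma}\label{lem:mirror}
Every mirror has the form $u^\perp$, where $u\in L$, $\ip uu=1$, and
\[
u\equiv\alpha e_i,\qquad\alpha^2\equiv1\pmod{I_i}
\]
for some $i$ and some $\alpha\in R$.
\end{lemma}
\begin{proof}
Write the reflection as $r(x)=x-2\ip xu u/\ip uu$, with $u\in L$ primitive. By unimodularity, $\ip xu=1$ for some $x\in L$, so $\ip uu$ divides $2$. Both $\ip uu$ and its conjugate are positive, so after rescaling $u$ by a unit we have $\ip uu\in\{1,2\}$.

Since $\ker\chi$ is torsion-free, there is an $i$ with $re_i\equiv-e_i\pmod{I_i}$. With $\alpha\coloneqq\ip{e_i}u$, this says that $\alpha u\equiv\ip uu e_i$. Pairing with $e_i$ gives $\alpha^2\equiv\ip uu\pmod{I_i}$. As $2$ is not a square modulo $\pp$, we must have $\ip uu=1$, and the claim follows.
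\end{proof}

The mirror determines $u$ up to sign, and hence determines $i$, which we call its \emph{index}. The square roots of $1$ are $\pm1$ in $R/\pp$, and $\pm1,\pm\omega$ in $R/11R$. We can therefore label the mirrors by the facets of $P$.

\begin{defin}
A mirror of index $i$ has \emph{type} $F_i$ if $\alpha\equiv\pm1\pmod{I_i}$. It has \emph{type} $F_i'$ if $i\le b$ and $\alpha\equiv\pm\omega\pmod{11}$.
\end{defin}

For a mirror $u^\perp$ of index $i$ and for $g\in\Lambda$, we have
\begin{equation}\label{eq:sign}
gu\equiv(-1)^{\chi_i(g)}u\pmod{I_i},
\end{equation}
so $\Lambda$ preserves types. Moreover, reducing modulo $\pp$ shows that $\chi$ sends the reflection in $u^\perp$ to the $i$-th basis vector of $\ZZ_2^{n+1}$. Since $\chi$ is injective on stabilizers, \emph{distinct mirrors through a common point have distinct indices}.

\subsection{Twisting the sign homomorphism}

Choose a point $o\in\HH^n$ on no mirror. For $1\le j\le b$ and $g\in\Lambda$, let $h_j(g)\in\ZZ_2$ be the parity of the number of mirrors of type $F_j'$ that separate $o$ from $go$. Such parities are additive along paths and $\Lambda$-invariant, so $h_j$ is a homomorphism and does not depend on $o$. We also set $h_0\coloneqq0$.

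Suppose that $g$ fixes a point $x$, and take $o$ close to $x$. Only mirrors through $x$ can separate $o$ from $go$. At most one of them has type $F_j'$, and $g$ preserves it. Hence, for $g\in\Lambda_x$,
\begin{equation}\label{eq:h}
h_j(g)=1\iff x\text{ lies on a mirror }u^\perp\text{ of type }F_j'\text{ with }gu=-u .
\end{equation}

Now define
\[
\rho\colon\Lambda\to V,\qquad\rho(g)\coloneqq\sum_{i=1}^{n+1}\chi_i(g)\,v_i+\sum_{j=1}^bh_j(g)\,v_{j+1}.
\]
Applying~\eqref{eq:h} at a generic point of a mirror, we see that $\rho$ sends the reflection in a mirror of type $F$ to the color $\lambda(F)$. In particular $\rho$ is onto, because $e_1^\perp,\dots,e_n^\perp$ are mirrors of types $F_1,\dots,F_n$.

\begin{lemma}\label{lem:free}
The group $\Gamma\coloneqq\ker\rho$ is torsion-free.
\end{lemma}
\begin{proof}
Let $g\in\Gamma$ have finite order, so that it fixes a point. The equation $\rho(g)=0$ means
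\[
\chi_j(g)=h_{j-1}(g)\quad(1\le j\le b),\qquad\chi_{b+1}(g)+h_b(g)=\chi_{b+2}(g)=\dots=\chi_{n+1}(g).
\]
By~\eqref{eq:sign} and~\eqref{eq:h}, if $\chi_j(g)=0$ then $h_j(g)=0$. Starting from $h_0=0$, we get $\chi_j(g)=h_j(g)=0$ for $j=1,\dots,b$ in turn. So $\chi_{b+1}(g),\dots,\chi_{n+1}(g)$ are all equal, and by Lemma~\ref{lem:forbidden} they are zero. Thus $\chi(g)=0$ and $g=1$.
\end{proof}

It follows that $M\coloneqq\HH^n/\Gamma$ is a connected closed hyperbolic manifold, on which $V\simeq\Lambda/\Gamma$ acts by isometries.

\section{Non-cobordant hyperbolic manifolds}\label{sec:main}

It remains to find the fixed points of $M$.

\begin{prop}\label{prop:M}
The manifold $M$ is modeled on $P$.
\end{prop}
\begin{proof}
Call $x\in\HH^n$ a \emph{corner} if $\rho(\Lambda_x)=V$, that is, if $\Lambda x=\Gamma x$. The fixed points of $M$ are exactly the $\Lambda$-orbits of corners.

\emph{Each corner determines a vertex.} If $x$ is a corner, then $\Lambda_x\simeq\ZZ_2^n$ by Lemma~\ref{lem:free}. This group acts faithfully on $T_x\HH^n$, so it is the full group of sign changes in some orthonormal basis. Hence $x$ lies on exactly $n$ mirrors, which are pairwise orthogonal. Their indices are distinct, so exactly one index $m$ is missing. We have $m>b$, since otherwise the product of the reflections of indices $b+1,\dots,n+1$ would contradict Lemma~\ref{lem:forbidden}. The types of the $n$ mirrors are therefore the facets at a vertex $\sigma(x)$ of $P$, which depends only on the orbit of $x$. Since $\rho$ sends reflections to colors, the tangent representation at the image of $x$ in $M$ is $T_{\sigma(x)}$.

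\emph{The vertex determines the orbit.} Let $u_i$, for $i\ne m$, be the vector given by Lemma~\ref{lem:mirror} for the mirror of index $i$ through $x$. These vectors are orthonormal, so $L$ is the direct sum of their span and its orthogonal complement $Ru_m$. Comparing Gram determinants shows that $\ip{u_m}{u_m}$ is $\omega$ times the square of a unit. After rescaling, we may assume that $\ip{u_m}{u_m}=\omega$ and that $u_m$ is a positive multiple of $x$. Modulo $\pp=I_m$, the vector $u_m$ has norm $1$ and is orthogonal to every $e_i$ with $i\ne m$, so $u_m\equiv\pm e_m$.

Let $x'$ be another corner with $\sigma(x')=\sigma(x)$, and construct a basis $(u_i')$ in the same way. The map $g\colon u_i\mapsto u_i'$ is an isometry of $L$ taking $x$ to $x'$, so $g\in G$. Since the types agree, for every $i$ we have $u_i\equiv\alpha_ie_i$ and $u_i'\equiv\pm\alpha_ie_i\pmod{I_i}$, with $\alpha_i$ invertible modulo $I_i$. Hence $ge_i\equiv\pm e_i\pmod{I_i}$, that is, $g\in\Lambda$.

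\emph{Every vertex occurs.} The mirrors $e_1^\perp,\dots,e_n^\perp$ meet at a corner, so some vertex occurs. As the edge graph of $P$ is connected, it suffices to take a corner $x$ and an edge $E$ at $\sigma(x)$, and to show that the other endpoint of $E$ occurs.

The $n-1$ facets containing $E$ correspond to $n-1$ mirrors through $x$, which meet in a line $\gamma$. Their colors span a subgroup $W<V$ of index $2$. The fixed set of $W$ in $M$ is a union of disjoint closed totally geodesic submanifolds. Its component through the image $\bar x$ of $x$ has dimension $1$, so it is a circle, covered by $\gamma$. The group $V/W$ acts on this circle as a reflection fixing $\bar x$, so it fixes a second point. Lift that point to a corner $x'\in\gamma$. Then $\sigma(x')$ is an endpoint of $E$, and it differs from $\sigma(x)$ by the previous step.
\end{proof}

We can now conclude.

\begin{mainthm}
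Every dimension $n\ge4$ contains a connected closed hyperbolic manifold that is non-cobordant.
\end{mainthm}
\begin{proof}
Choose $b$ as in Proposition~\ref{prop:N}, so that $N$ is non-cobordant. By Proposition~\ref{prop:M} and Lemma~\ref{lem:compare}, the connected closed hyperbolic manifold $M$ is cobordant to $N$.
\end{proof}

\subsection{Even dimensions}
When $n$ is even we have $b=0$, so neither the prime $\qq$ nor the maps $h_j$ enter the definition of $M$. The group is simply
\[
\Gamma=\{g\in G: g\equiv\pm1\pmod\pp\},
\]
and $M$ is cobordant to $\RP^n$. The parity of the Euler characteristic is a cobordism invariant, so there is a connected closed hyperbolic manifold of odd Euler characteristic in every even dimension $n\ge2$.

\end{document}
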